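\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\1{\mathbf{1}}
\def\e{\varepsilon}
\def\en{\mathfrak{e}}
\def\eN{\mathrm{e}_N}
\def\E{\mathcal{E}}
\def\Ha{\mathcal{H}}
\DeclareMathOperator{\erfc}{erfc}
\DeclareMathOperator{\erf}{erf}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{\bf Flattening without invasion\\ for reaction-diffusion equations in $\R^N$:\\ a universal gradient bound and a parabolic De Giorgi theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We study the level sets of solutions of $\partial_tu=\Delta u+f(t,u)$ in $\R^N$ which start from the indicator function of a subgraph. We first show that, whatever the reaction, their modulus of continuity is controlled by the curve shortening flow. The resulting gradient bound is explicit, has the optimal order, and is independent of the reaction, of the level and of the dimension. It characterizes the initial graphs with bounded local oscillations for which uniform flattening occurs, and it proves the uniform flattening conjecture of Hamel and Rossi with no hypothesis on the reaction. We then consider balanced reactions, such as that of the Allen-Cahn equation. We prove, in every dimension, that a monotone ancient solution whose level sets grow at most linearly in the parabolic distance is a stationary planar layer. This is the time-dependent counterpart of a theorem of Savin. It follows that all solutions starting at bounded distance from a Lipschitz subgraph are asymptotically locally planar, with no convexity condition.
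\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{General framework}

We consider solutions $0\le u\le1$ of
\begin{equation}\label{eq}
\partial_tu=\Delta u+f(t,u),\qquad x=(x',x_N)\in\R^{N-1}\times\R,\quad N\ge2,
\end{equation}
where $f\in C^1([0,+\infty)\times[0,1])$ and $f(t,0)=f(t,1)=0$. The basic initial condition is
\begin{equation}\label{u0}
u_0=\1_U,\qquad U=\{x_N\le\gamma(x')\},
\end{equation}
with $\gamma$ measurable and locally bounded. For $t>0$ the solution then satisfies $\partial_{x_N}u<0$, and it tends to $1$ and $0$ as $x_N\to-\infty$ and $+\infty$. Each level set is therefore the graph of a $C^1$ function, defined by
$$u(t,x',X_\lambda(t,x'))=\lambda,\qquad\lambda\in(0,1).$$
As in \cite{HR}, $\Omega(u)$ is the set of locally uniform limits of $u(t_n,x_n+\cdot)$, with $t_n\to+\infty$ and $(x_n)$ arbitrary. The solution is \emph{asymptotically locally planar} if each element of $\Omega(u)$ depends on one Euclidean variable only.

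\subsection{Main questions and outline of the paper}

Hamel and Rossi \cite{HR} ask when the graphs of $X_\lambda(t,\cdot)$ flatten and when $u$ is asymptotically locally planar, a property which they relate to De Giorgi's conjecture. Their results and conjectures assume that the state $1$ invades the state $0$. We address two questions which this leaves open.

The first is whether flattening depends on the reaction at all. For uniform flattening it does not: one explicit estimate holds for every $f$ (Theorem~\ref{thA}).

The second is what happens when the two states have equal strength. Fronts then have zero speed, and asymptotic one-dimensional symmetry becomes a Bernstein-type problem for ancient solutions. We solve that problem under a linear growth condition (Theorem~\ref{thB}) and deduce the large-time behavior for all Lipschitz initial interfaces (Theorem~\ref{thC}).

Section~\ref{sec2} recalls earlier work. The new results are stated in Sections~\ref{sec3} and~\ref{sec4}, and proved in Sections~\ref{sec5} and~\ref{sec6}.

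\subsection{Some notations}

We write $u_t=\partial_tu$, $u_i=\partial_{x_i}u$, $\nabla'=\nabla_{x'}$ and $\eN=(0,\dots,0,1)$. For a unit vector $\nu$, we set $u_\nu=\nu\cdot\nabla u$, and $x^\top$ is the projection of $x$ on $\nu^\perp$. Integrals without a specified domain are over the whole space. The positive constants $c$ and $C$ may change from line to line. We use $\erfc z=1-\erf z=\frac2{\sqrt\pi}\int_z^{\infty}e^{-s^2}ds$.

The oscillation of the initial graph is measured by
$$m(r):=\sup_{|x'-y'|\le r}|\gamma(x')-\gamma(y')|.$$
We say that $\gamma$ has \emph{bounded local oscillations} if $m(1)<+\infty$. Since $m$ is nondecreasing and subadditive, the \emph{large-scale slope}
$$\ell:=\lim_{r\to+\infty}\frac{m(r)}r$$
then exists and is finite. The case $\ell=0$ is called \emph{vanishing global mean} in \cite{HR}.

\section{Hypotheses and known results}\label{sec2}

\subsection{Known flattening results}

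For bounded $\gamma$, flattening is known for bistable reactions \cite{BH,MN,MNT,RR} and for classes of multistable ones \cite{P}. See also \cite{Ki} for pushed fronts, and \cite[Section~2.5]{HR} for the Fisher-KPP case. These works rely on the stability or the classification of planar fronts. The rate $t^{-1/2}$ is obtained in \cite{RW} for small bounded perturbations of spectrally stable fronts, including those of systems.

For unbounded $\gamma$ with $\ell=0$, Hamel and Rossi \cite{HR2} proved that $\nabla'u\to0$ uniformly when $f>0$ and $f(s)/s$ is nonincreasing in $(0,1)$. They conjectured \cite[Conjecture~3.4]{HR} that, if $f=f(u)$ has a front with positive speed and $\nabla\gamma\to0$ at infinity, then $\nabla'u\to0$ uniformly, and $\nabla X_\lambda\to0$ uniformly in $x'$ and in $\lambda\le\lambda_0<1$. They also showed that the condition $\gamma=o(|x'|)$ is not sufficient \cite[Proposition~3.5]{HR}.

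\subsection{Balanced reactions and De Giorgi's conjecture}

The results of Section~\ref{sec4} use the following assumption. It holds for the Allen-Cahn reaction $f(u)=u(1-u)(u-1/2)$, and it allows any number of intermediate zeros.

\begin{hypothesis}\label{hyp}
The function $f=f(u)$ is of class $C^2([0,1])$, with $f(0)=f(1)=0$, $f'(0)<0$ and $f'(1)<0$. The potential $W(u):=-\int_0^uf$ is positive in $(0,1)$, and $W(1)=0$.
\end{hypothesis}

The \emph{planar layers} are then the steady states $\varphi(x\cdot\nu+a)$ with $|\nu|=1$ and $a\in\R$, where $\varphi'=-\sqrt{2W(\varphi)}$ and $\varphi(0)=1/2$. Their energy per unit area is $\sigma:=\int_0^1\sqrt{2W}$.

Savin \cite{S} proved that monotone steady states connecting $1$ to $0$ are planar if $N\le8$, and in every dimension if the interface grows at most linearly. The case of Lipschitz level sets is in \cite{BBG}, another proof of Savin's flatness theorem is in \cite{WK}, and counterexamples exist for $N\ge9$ \cite{DKW}. For the recent work on the stationary conjecture without limits at infinity, see \cite{CFFFS,LLW,OA}.

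Banerjee and Garofalo \cite{BG} proposed the analogous problem for monotone ancient solutions. Some extra condition is needed, because of the nonplanar traveling waves of \cite{CGHNR}. Nguyen and Wang \cite{NW} proved that eternal solutions are planar if their energy density is close to that of one layer at all scales. The recent preprint \cite{CE} is also devoted to the classification of entire solutions of this equation. We do not use it, and we have not compared its statements with Theorem~\ref{thB} in detail.

\section{General reactions: a universal flattening estimate}\label{sec3}

\begin{theorem}\label{thA}
Let $u$ solve \eqref{eq}-\eqref{u0}, where $\gamma$ has bounded local oscillations. Then, for all $t>0$ and $\lambda\in(0,1)$,
\begin{equation}\label{main}
\ell\ \le\ \|\nabla X_\lambda(t,\cdot)\|_\infty\ \le\ \frac{q}{\erfc\big(\frac14\sqrt{1+q^2}\big)},\qquad\text{where }\ q=\frac{m(\sqrt t)}{\sqrt t}.
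\end{equation}
Moreover, $\|\nabla X_\lambda(t,\cdot)\|_\infty\to\ell$ as $t\to+\infty$, uniformly in $\lambda\in(0,1)$.
\end{theorem}

The upper bound is at most $2q$ when $q\le1$. It involves neither $f$, nor $\lambda$, nor $N$. It thus applies to standing fronts, to degenerate terraces, to arbitrary dependence on time, and to the far tails of the solution.

The estimate is sharp in both regimes of $q$. Take $f=0$ and $\gamma=M\,\mathrm{sign}(x_1)$, so that $q=2M/\sqrt t$. The heat kernel gives $X_{1/2}(t,0)=0$ and
$$|\nabla X_{1/2}(t,0)|=\erf(q/4)\,e^{q^2/16}.$$
So the linear behavior of \eqref{main} as $q\to0$ and its exponent $q^2/16$ as $q\to+\infty$ cannot be improved.

\begin{corollary}\label{cor}
Let $f=f(u)$ be any $C^1$ function vanishing at $0$ and $1$, and let $u$ be as in Theorem~\ref{thA}. The level sets flatten uniformly in $x'$ if and only if $\ell=0$. In that case,
$$\sup_{\lambda\in(0,1)}\|\nabla X_\lambda(t,\cdot)\|_\infty+\|\nabla'u(t,\cdot)\|_\infty=O\big(m(\sqrt t)/\sqrt t\big)\quad\text{as }t\to+\infty.$$
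In particular:
\begin{itemize}
\item[\rm(i)] Conjecture~3.4 of \cite{HR} holds for every such $f$, uniformly in $\lambda\in(0,1)$;
\item[\rm(ii)] the rate is $O(t^{-1/2})$ if $\gamma$ is bounded, and $O(t^{-\beta/2})$ if $\gamma$ is $C^1$ outside a compact set and $\nabla\gamma=O(|x'|^{-\beta})$ at infinity, with $0<\beta<1$;
\item[\rm(iii)] if $\gamma$ is almost periodic, the oscillation of $X_\lambda(t,\cdot)$ over $\R^{N-1}$ tends to $0$, uniformly in $\lambda$.
\end{itemize}
\end{corollary}

These statements come from a comparison with the curve shortening flow.

\begin{theorem}\label{thcsf}
Let $\omega:[0,T]\times(0,+\infty)\to[0,+\infty)$ be continuous, of class $C^{1,2}$ for $t>0$, and such that
\begin{equation}\label{csf}
\omega_t\ge\frac{\omega_{rr}}{1+\omega_r^2}.
\end{equation}
Let $u$ solve \eqref{eq}-\eqref{u0}. If $|\gamma(x')-\gamma(y')|\le2\,\omega(0,|x'-y'|/2)$ for all $x'\neq y'$, then
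$$|X_\lambda(t,x')-X_\lambda(t,y')|\le2\,\omega(t,|x'-y'|/2)$$
for all $t\in(0,T]$, $\lambda\in(0,1)$ and $x'\ne y'$.
\end{theorem}

Andrews and Clutterbuck \cite{AC} proved an estimate of this form for graphs moving by mean curvature, by refining Kruzhkov's doubling of variables \cite{Kr}. Here the level sets satisfy no closed equation. The new point is to double the variables along a moving curve of translations. The reaction then contributes only a term of order zero.

\section{Balanced reactions: a parabolic De Giorgi theorem}\label{sec4}

\begin{theorem}\label{thB}
Assume Hypothesis~\ref{hyp} and let $N\ge2$ be arbitrary. Let $u:(-\infty,0]\times\R^N\to[0,1]$ be a solution of $u_t=\Delta u+f(u)$ which is nonincreasing in $x_N$. Suppose that, for each $\lambda\in(0,1)$, there is $K_\lambda$ such that
\begin{equation}\label{growth}
\begin{cases}u(t,x)<\lambda&\text{if }\ x_N>K_\lambda(1+|x'|+\sqrt{|t|}),\\ u(t,x)>\lambda&\text{if }\ x_N<-K_\lambda(1+|x'|+\sqrt{|t|}).\end{cases}
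\end{equation}
Then $u$ is a planar layer. In particular, it does not depend on $t$.
\end{theorem}

No smallness, energy bound or gradient bound is assumed. Monotonicity cannot be dropped, as shown by the ancient solutions of \cite{DG} with three parallel layers at distance $O(\log|t|)$. Nor can linear growth be replaced by quadratic growth: for $N\ge3$, the level sets of the waves of \cite{CGHNR} grow like $|x'|^2+|t|$. We do not know what happens between these two rates.

\begin{theorem}\label{thC}
Assume Hypothesis~\ref{hyp}. Let $U$ be the subgraph of a function with bounded local oscillations and large-scale slope $\ell$. Let $u$ solve \eqref{eq} with a measurable initial condition such that $\1_U\le u_0\le\1_{U+M\eN}$ for some $M\ge0$. Then
$$\Omega(u)\subset\{0,1\}\cup\big\{\varphi(x\cdot\nu+a):\ a\in\R,\ |\nu|=1,\ |\nu'|\le\ell\,\nu_N\big\},$$
and $\|u_t(t,\cdot)\|_\infty\to0$ as $t\to+\infty$.
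\end{theorem}

Thus $u$ is asymptotically locally planar for every Lipschitz initial interface, whatever its slope and shape. This is specific to the balanced case: for invading bistable or Fisher-KPP reactions, the property fails when $U$ is $V$-shaped \cite[Section~2.5]{HR}. When $\ell=0$, the only nonconstant limits are the horizontal layers. The local conjectures 3.2 and 3.6 of \cite{HR}, which involve a one-sided condition on $\gamma$, are not addressed here.

\section{General reactions: proofs of Theorems~\ref{thA} and~\ref{thcsf}, and Corollary~\ref{cor}}\label{sec5}

In this section, $\Lambda$ is a bound for $|\partial_uf|$ on the time interval under consideration.

\subsection{Proof of Theorem~\ref{thcsf}}

Fix a unit vector $\xi\in\R^{N-1}$ and set $P(t,r):=(r\xi,\omega(t,r))\in\R^N$. We claim that
\begin{equation}\label{twopoint}
Z(t,x,r):=u(t,x+P(t,r))-u(t,x-P(t,r))\le0
\end{equation}
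for $t\in[0,T]$, $x\in\R^N$ and $r>0$. This implies the theorem. Indeed, the choice $x-P=(y',X_\lambda(t,y'))$ gives $X_\lambda(t,y'+2r\xi)\le X_\lambda(t,y')+2\omega(t,r)$.

At $t=0$, \eqref{twopoint} follows from the assumption on $\gamma$. Mollifying $u_0$ preserves this inequality and the monotonicity in $x_N$, and the corresponding solutions converge pointwise to $u$ for $t>0$. We may thus assume that $u$ is continuous up to $t=0$ and has a bounded spatial gradient. Since $u_N\le0$ and $\omega\ge0$, we then have $Z\le Cr$.

Write $u^\pm$ for $u$ evaluated at $(t,x\pm P)$, and use the same convention for its derivatives. With $p:=P_r=(\xi,\omega_r)$,
\begin{align*}
Z_t&=\Delta_xZ+f(t,u^+)-f(t,u^-)+(u_N^++u_N^-)\,\omega_t,\\
Z_{rr}&=D_x^2Z(p,p)+(u_N^++u_N^-)\,\omega_{rr}.
\end{align*}
Divide the second identity by $|p|^2=1+\omega_r^2$ and subtract it from the first. By \eqref{csf} and $u_N\le0$, we get
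\begin{equation}\label{LZ}
Z_t\le\Big(\Delta_xZ-\frac{D_x^2Z(p,p)}{|p|^2}\Big)+\frac{Z_{rr}}{|p|^2}+\Lambda|Z|.
\end{equation}
The second-order part is $\mathrm{tr}(\mathcal A\,D^2_{x,r}Z)$ for a symmetric matrix $0\le\mathcal A\le\mathrm{Id}$ of size $N+1$.

Suppose that $Z>0$ somewhere. For small $\eta>0$, the function
$$e^{-\Lambda t}Z-\eta\big(|x|^2+r^2+(2N+3)t\big)$$
then has a positive maximum. Since $Z\le\min(1,Cr)$, it is attained at a point where $r>0$, and there $t>0$ and $Z>0$. At this point, \eqref{LZ} yields
$$(2N+3)\eta\le e^{-\Lambda t}(Z_t-\Lambda Z)\le2\eta\,\mathrm{tr}\mathcal A\le(2N+2)\eta,$$
a contradiction. \qed

\subsection{Proofs of Theorem~\ref{thA} and Corollary~\ref{cor}}

\begin{proof}[Proof of Theorem~\ref{thA}]
\emph{Step 1: an explicit barrier.} Let $M\ge0$ and $L>0$ be such that $m(r)\le2M+Lr$ for all $r>0$. Set $a:=L^2/(1+L^2)$ and let $\theta$ be the solution, given by the heat kernel, of
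$$\theta_t=a\,\theta_{zz},\qquad\theta(0,z)=L^{-1}\mathrm{sign}(z)\,(|z|-M)^+,\qquad z\in\R.$$
For $t>0$, one has $\theta(t,0)=0$, $0<\theta_z\le1/L$, $\theta_{zz}\ge0$ for $z\ge0$, and
$$\theta_z(t,0)=L^{-1}\erfc\big(M/(2\sqrt{at})\big).$$
Let $\omega(t,\cdot)$ be the inverse function of $\theta(t,\cdot)$ on $(0,+\infty)$. It extends continuously to $t=0$ by $\omega(0,r)=M+Lr$, and
$$\omega_t-\frac{\omega_{rr}}{1+\omega_r^2}=\frac{\theta_{zz}}{\theta_z}\Big(\frac1{1+\theta_z^2}-a\Big)\ge0.$$
By convexity of $\theta$, we have $\omega(t,r)\le r/\theta_z(t,0)$. Theorem~\ref{thcsf} gives
\begin{equation}\label{ML}
\|\nabla X_\lambda(t,\cdot)\|_\infty\le L\Big/\erfc\Big(\frac{M\sqrt{1+L^2}}{2L\sqrt t}\Big).
\end{equation}

\emph{Step 2: upper bounds.} If $q=0$, then $\gamma$ is constant and there is nothing to prove. Otherwise, subadditivity gives $m(r)\le q\sqrt t+qr$, and \eqref{ML} with $2M=q\sqrt t$ and $L=q$ is the upper bound in \eqref{main}. Next, every $L>\ell$ is admissible in Step~1 for some $M$. Hence $\limsup_{t\to+\infty}\sup_\lambda\|\nabla X_\lambda(t,\cdot)\|_\infty\le\ell$.

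\emph{Step 3: lower bound.} By comparison,
\begin{equation}\label{tails}
u\le e^{\Lambda t}e^{t\Delta}\1_U,\qquad1-u\le e^{\Lambda t}e^{t\Delta}\1_{\R^N\setminus U}.
\end{equation}
The distance from $x$ to the other side of the graph of $\gamma$ is at least $(|x_N-\gamma(x')|-m(1))/(1+m(1))$. So $X_\lambda(t,\cdot)-\gamma$ is bounded for each $t$ and $\lambda$. Therefore $m(r)\le r\|\nabla X_\lambda(t,\cdot)\|_\infty+C_{t,\lambda}$, and we let $r\to+\infty$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
On the level set $\{u=\lambda\}$ one has $\nabla'u=-u_N\nabla X_\lambda$, and $u_N$ is bounded for $t\ge1$. The first assertions thus follow from Theorem~\ref{thA}.

For (i) and (ii), a segment of length at most $r$ lies either in $\{|x'|\le3r\}$ or in $\{|x'|\ge2r\}$. Bounding $|\gamma|$ in the first case and $|\nabla\gamma|$ in the second, we find $m(r)=o(r)$ if $\nabla\gamma\to0$, and $m(r)=O(r^{1-\beta})$ if $\nabla\gamma=O(|x'|^{-\beta})$.

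For (iii), given $\e>0$, there is $R$ such that every ball of radius $R$ contains a vector $h'$ with $\|\gamma(\cdot+h')-\gamma\|_\infty\le\e$. By comparison, $X_\lambda(t,\cdot)$ satisfies the same inequality. Its oscillation is then at most $\e+R\|\nabla X_\lambda(t,\cdot)\|_\infty$.
\end{proof}

\section{Balanced reactions: proofs of Theorems~\ref{thB} and~\ref{thC}}\label{sec6}

Hypothesis~\ref{hyp} is assumed from now on. The proof of Theorem~\ref{thB} has four parts. A Riccati inequality bounds the energy (Section~\ref{s61}). A blow-down then shows that the Gaussian energy never exceeds that of one layer (Section~\ref{s62}). The stability of the Gaussian isoperimetric inequality turns this into a bound on the height of the interface (Section~\ref{s63}). Finally, the same Riccati inequality forces the solution to be planar (Section~\ref{s64}). The last two parts play the role of the gap theorem of \cite{NW}, with a different proof which applies to ancient solutions.

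We set
$$\en:=\tfrac12|\nabla u|^2+W(u),\qquad\psi:=\frac1\sigma\int_0^u\sqrt{2W},\qquad\en_\nu:=\en+\sigma\psi_\nu=\tfrac12\big|\nabla u+\sqrt{2W(u)}\,\nu\big|^2,$$
where $\nu$ is a unit vector and $\psi_\nu=\nu\cdot\nabla\psi$. We also use the kernels
$$\rho_{s,y}(x):=(4\pi s)^{-\frac{N-1}2}e^{-|x-y|^2/4s},\qquad G_s^\nu(x):=(4\pi s)^{-\frac{N-1}2}e^{-|x^\top|^2/4s}.$$

\subsection{Gradient and energy estimates}\label{s61}

The first lemma is a version of Modica's inequality \cite{Mo}. See \cite{BG,I,So} for closely related parabolic statements.

\begin{lemma}\label{modica}
Every solution $u:(0,T]\times\R^N\to[0,1]$ satisfies $\frac12|\nabla u|^2\le W(u)+C/t$, where $C$ depends only on $f$. In particular, ancient solutions satisfy $|\nabla u|^2\le2W(u)$.
\end{lemma}

\begin{proof}
Let $g(u):=\cosh B-\cosh(B(u-\frac12))$ with $B\ge1$. Then $g>0$ and $g''\le-1$ on $[0,1]$. Near $0$ and $1$ one has $fg'\le0$, and elsewhere $W$ is bounded below while $|g'|\le|g''|/B$. So $2Wg''+fg'\le0$ on $[0,1]$ if $B$ is large.

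After an arbitrarily small shift in time, we may assume that $\nabla u$ is bounded. Set $Q:=\frac12|\nabla u|^2-W(u)-g(u)/t$ and $k:=-f(u)+g'(u)/t$, so that $D^2u\,\nabla u=\nabla Q+k\nabla u$. On the set $\{Q>0\}$, both $t$ and $|\nabla u|$ are bounded away from $0$, and $|D^2u|^2\ge k^2+2k\nabla u\cdot\nabla Q/|\nabla u|^2$. On this set,
\begin{align*}
Q_t-\Delta Q+\frac{2k\nabla u\cdot\nabla Q}{|\nabla u|^2}&\le\frac{|\nabla u|^2g''+fg'}t+\frac{g-g'^2}{t^2}\\
&\le\frac{2Wg''+fg'}t+\frac{2gg''+g-g'^2}{t^2}\le0.
\end{align*}
The drift is bounded there, so the maximum principle gives $Q\le0$.
\end{proof}

The equation implies
\begin{equation}\label{stress}
\dv(u_i\nabla u)-\partial_{x_i}\en=u_iu_t,\qquad\partial_t\en=\dv(u_t\nabla u)-u_t^2.
\end{equation}
For a positive weight $G(t,x)$ for which the integrations by parts are justified, this gives
$$\frac d{dt}\int\en\,G=-\int(u_t+\nabla u\cdot\nabla\log G)^2G+\int\en\,(G_t+\Delta G)-\int G\,D^2\log G(\nabla u,\nabla u).$$
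We evaluate $u$ at time $t=t_0-s$. The choice $G=\rho_{s,y}$ gives Ilmanen's monotonicity formula \cite{I}:
\begin{equation}\label{mono}
\frac d{ds}\int\en\,\rho_{s,y}=\int\Big(u_t-\frac{(x-y)\cdot\nabla u}{2s}\Big)^2\rho_{s,y}+\frac1{2s}\int\Big(W(u)-\frac{|\nabla u|^2}2\Big)\rho_{s,y}.
\end{equation}
For ancient solutions, both terms are nonnegative.

Until the end of Section~\ref{s64}, $u$ is as in Theorem~\ref{thB}. By the strong maximum principle, $0<u<1$. Set $r_t:=1+\sqrt{|t|}$. Fix $\kappa>0$ and $\delta\in(0,1/2)$ such that $f(u)\le-\kappa u$ and $\psi<1/4$ when $u\le\delta$, while $f(u)\ge\kappa(1-u)$ and $\psi>3/4$ when $u\ge1-\delta$.

We say that $u$ is \emph{confined in the direction $\nu$} if, for some $K\ge1$,
$$u\le\delta\ \text{ where }x\cdot\nu\ge K(r_t+|x^\top|),\qquad u\ge1-\delta\ \text{ where }x\cdot\nu\le-K(r_t+|x^\top|).$$
By \eqref{growth}, this holds for $\nu=\eN$. Confinement implies
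\begin{equation}\label{decay}
\min(u,1-u)+\en+u_t^2\le Ce^{-c|x\cdot\nu|}\quad\text{where }|x\cdot\nu|\ge4K(r_t+|x^\top|).
\end{equation}
Indeed, with $r=|x\cdot\nu|/(4K)$, the cylinder $[t-r,t]\times B_r(x)$ lies in one of the two regions above. There $u$ or $1-u$ is a subsolution of $\partial_t-\Delta+\kappa$. Exponential barriers and interior estimates give \eqref{decay}.

\begin{lemma}\label{riccati}
Suppose that $u$ is confined in a direction $\nu$ with $\nu_N>0$. Fix $t_0\ge0$. For $s\ge\max(1,t_0)$ and $b\in\R$, define, at time $t=t_0-s$,
$$\E(s):=\int\en_\nu\,G_s^\nu=\int\en\,G_s^\nu-\sigma,\qquad H(s,b):=\int(x\cdot\nu-b)^2u_\nu^2\,G_s^\nu.$$
Then
$$\E'(s)\ge\frac{\nu_N^4}{16}\,\frac{\E(s)^2}{H(s,b)}-\frac{\E(s)}s.$$
\end{lemma}

\begin{proof}
Write $G=G_s^\nu$ and $D:=u_t-x^\top\!\cdot\nabla u/(2s)$. All integrals converge by \eqref{decay}. Since $\en_\nu\ge\frac12|(\nabla u)^\top|^2$,
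$$\E'=\int D^2G-\frac1{2s}\int|(\nabla u)^\top|^2G\ge\int D^2G-\frac\E s.$$
Multiplying the $\nu$-component of the first identity in \eqref{stress} by $(x\cdot\nu-b)G$ gives
$$\int(\en-u_\nu^2)\,G=\int(x\cdot\nu-b)\,u_\nu D\,G\le H^{1/2}\Big(\int D^2G\Big)^{1/2}.$$
It remains to check that $\en-u_\nu^2\ge\nu_N^2\en_\nu/4$. The vector $p:=-\nabla u/\sqrt{2W(u)}$ satisfies $|p|\le1$ and $p_N\ge0$, and
$$\en_\nu=W\,(1+|p|^2-2\,p\cdot\nu),\qquad\en-u_\nu^2=W\,(1+|p|^2-2(p\cdot\nu)^2).$$
If $p\cdot\nu\ge0$, then $\en-u_\nu^2\ge\en_\nu$. If $p\cdot\nu<0$, then $|p\cdot\nu|\le|\nu'|$, so $\en-u_\nu^2\ge W\nu_N^2$, whereas $\en_\nu\le4W$.
\end{proof}

We first use this lemma with $\nu=\eN$ and $b=0$. Monotonicity and Lemma~\ref{modica} give $\int_\R u_N^2\,dx_N\le\sigma$. Together with \eqref{decay} and $|t|\le s$, this yields $H(s,0)\le Cs$. Hence $s\E'\ge\E^2/C_1-\E$, with $C_1$ independent of $t_0$. If $\E$ exceeded $C_1$, it would blow up at a finite value of $s$. Therefore
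\begin{equation}\label{energy}
\int\en(t,\cdot)\,G_s^{\eN}\le C\qquad\text{for all }t\le0\text{ and }s\ge\max(1,|t|).
\end{equation}

\subsection{The blow-down is a hyperplane of multiplicity one}\label{s62}

\begin{lemma}\label{unit}
For all $t\le0$, $s>0$ and $y\in\R^N$, one has $\int\en(t,\cdot)\rho_{s,y}\le\sigma$.
\end{lemma}

\begin{proof}
\emph{Step 1: rescaling.} By \eqref{mono} and \eqref{energy}, the function $\Theta(s):=\int\en(-s,\cdot)\rho_{s,0}$ is nondecreasing and bounded. Choose $s_k\to+\infty$ with $s_k\Theta'(s_k)\to0$. Dropping the index $k$ from the first three quantities, set
$$\e:=s_k^{-1/2},\quad v(x):=u(-s_k,x/\e),\quad w(x):=\e^{-2}u_t(-s_k,x/\e),\quad\mu_k:=\frac\e2|\nabla v|^2+\frac{W(v)}\e.$$
By \eqref{mono},
\begin{equation}\label{almost}
\e\Big(w-\frac{x\cdot\nabla v}2\Big)^2\to0\quad\text{and}\quad\mu_k-\e|\nabla v|^2\to0\quad\text{in }L^1_{loc}(\R^N).
\end{equation}
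By \eqref{energy}, $\int_{|x'|<R}\mu_k\le CR^{N-1}$ for $R\ge1$. By \eqref{decay}, the region $\{|x_N|\ge4K(2+|x'|)\}$ contributes exponentially small terms to all the integrals below.

Let $\psi_k$ be the rescaled function $\psi$. Then $\sigma|\nabla\psi_k|\le\mu_k$ and $W(v)\le\e\mu_k$. Along a subsequence, $v$ and $\psi_k$ therefore converge in $L^1_{loc}$ to $\1_E$, where $E$ has locally finite perimeter, and $\mu_k\rightharpoonup\mu\ge\sigma|D\1_E|$ as measures. By monotonicity, $E=\{x_N<h(x')\}$ with $h$ locally bounded. Moreover,
\begin{equation}\label{height}
\int_\R|x_N-h(x')|\,|v_N|\,dx_N=\int_\R|v-\1_E|\,dx_N\to0\quad\text{in }L^1_{loc}(\R^{N-1}).
\end{equation}

\emph{Step 2: a calibration.} This step is a limiting form of the idea that a monotone solution is calibrated by its translates, see \cite{AAC}. Define
$$V_k(x'):=\frac1\sigma\int_\R\e\,v_N\nabla v\,dx_N\in\R^N.$$
Since $\e|\nabla v|\le\sqrt{2W(v)}$ and $v_N\le0$, we have $|V_k|\le1$. Let $V=(V',V_N)$ be a weak-$*$ limit. Take $\eta\in C^1_c(\R^{N-1})$, and test the rescaled identity \eqref{stress} with $i=N$ against $\eta$ and $x_N\eta$:
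$$\int\e v_N(\nabla'v\cdot\nabla\eta+\eta w)=0,\qquad\int\eta\mu_k=\int\e v_N\big(\eta v_N+x_N\nabla'v\cdot\nabla\eta+x_N\eta w\big).$$
Up to errors tending to $0$, we may replace $w$ by $x\cdot\nabla v/2$, by \eqref{almost}. We may then replace $x_N$ by $h(x')$, by \eqref{height} and the bound $\e|\nabla v|\le C$. In the limit,
$$\dv V'=\tfrac12(x',h)\cdot V\in L^\infty_{loc},\qquad\int\eta\,d\mu=\sigma\int\big(\eta V_N+h\dv(\eta V')\big)dx'.$$

Now let $\eta\ge0$ and $\zeta:=\eta(x')\chi(x_N)$, where $0\le\chi\le1$ is a cutoff equal to $1$ on an interval containing the values of $h$ on the support of $\eta$. Regard $V$ as a vector field in $\R^N$. The last identity reads
$$\int\eta\,d\mu=\sigma\int_E\dv(\zeta V).$$
By mollifying $V$, one gets $\int_F\dv(\zeta V)\le\int\zeta\,d|D\1_F|$ for every set $F$ of locally finite perimeter. Taking $F=E$ shows that $\mu=\sigma|D\1_E|$ and that equality holds for $E$. Consequently, if $E\triangle F\Subset B_R$ and $\zeta=1$ in $B_R$,
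$$|D\1_E|(B_R)\le|D\1_F|(B_R)+\|\dv V\|_{L^\infty(B_R)}|E\triangle F|.$$
We use the regularity theorem for sets with this property \cite[Theorems~21.8 and~28.1]{Ma}. For a suitable representative of $E$, the reduced boundary $S$ is a $C^{1,\alpha}$ hypersurface. The set $\Sigma:=\partial E\setminus S$ is closed, empty if $N\le7$, and of dimension at most $N-8$ otherwise. Moreover, $\Ha^{N-1}(S\cap B_r(x))\le Cr^{N-1}$ for $r\le1$, locally uniformly in $x$.

\emph{Step 3: $S$ is a self-shrinker.} Write $\rho=\rho_{1,0}$ and let $n$ be the outer normal of $E$. For $Y\in C^1_c(\R^N,\R^N)$, testing \eqref{stress} against $\rho Y$ gives
$$\int\Big[\mu_k\Big(\dv Y-\frac{x\cdot Y}2\Big)-\e\,\nabla v\cdot DY\,\nabla v\Big]\rho=\int\e\Big(w-\frac{x\cdot\nabla v}2\Big)(Y\cdot\nabla v)\,\rho\to0.$$
We have $\e|\nabla v|^2\le\sigma|\nabla\psi_k|\le\mu_k$, and by \eqref{almost} all three converge to $\sigma|D\1_E|$, with differences tending to $0$ in $L^1_{loc}$. Reshetnyak's continuity theorem \cite[Theorem~2.39]{AFP} then yields $\e\nabla v\otimes\nabla v\rightharpoonup\sigma\,n\otimes n\,|D\1_E|$. Hence $\int_S(\dv_SY-x\cdot Y/2)\rho=0$. So $S$ is smooth and has mean curvature $x\cdot n/2$. With $\mathrm{II}$ denoting its second fundamental form, it follows \cite[Section~5]{CM} that
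\begin{equation}\label{jacobi}
\rho^{-1}\dv_S(\rho\nabla_Sn_N)=-|\mathrm{II}|^2n_N.
\end{equation}

\emph{Step 4: $S$ is a hyperplane.} For smooth entire graphs, this is due to \cite{EH,WL}. Here $0\le n_N\le1$, because $E$ is a subgraph. Multiplying \eqref{jacobi} by $\phi^2(1-n_N)\rho$, where $\phi$ is Lipschitz with compact support in $S$, we get
$$\int_S\phi^2|\nabla_Sn_N|^2\rho\le4\int_S|\nabla_S\phi|^2\rho.$$
The size of $\Sigma$ and the area bounds, at small and large scales, provide cutoffs $\phi\to1$ for which the right-hand side tends to $0$. Thus $n_N$ is locally constant on $S$.

Since $E$ is not invariant under vertical translations, $n_N>0$ on some component $S_0$. By \eqref{jacobi}, $\mathrm{II}=0$ on $S_0$, and then $x\cdot n=0$ there. So $S_0$ lies in a nonvertical hyperplane $\Pi$ through the origin. It is open and closed in the connected set $\Pi\setminus\Sigma$, hence equal to it. As $E$ is a subgraph, it is the half-space below $\Pi$. Therefore $\int\rho\,d\mu=\sigma$.

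Finally, by \eqref{mono} and the growth bound on $\mu_k$,
$$\int\en(t,\cdot)\rho_{s,y}\le\int\en(-s_k,\cdot)\rho_{s+t+s_k,y}=\int\mu_k\,\rho_{1+\e^2(s+t),\,\e y}\longrightarrow\sigma.\qedhere$$
\end{proof}

\subsection{Flatness from Gaussian isoperimetry}\label{s63}

Let $\mathbf g_d$ be the standard Gaussian measure in $\R^d$. We use the main theorem of Barchiesi, Brancolini and Julin \cite{BBJ}, in the following case. If $F\subset\R^d$ is open with $C^1$ boundary and $\mathbf g_d(F)=1/2$, then
\begin{equation}\label{bbj}
1-\sqrt{2\pi}\,\Big|\int_Fz\,d\mathbf g_d\Big|\le C\,(\mathcal P(F)-1),\qquad\mathcal P(F):=(2\pi)^{-\frac{d-1}2}\int_{\partial F}e^{-|z|^2/2}d\Ha^{d-1},
\end{equation}
with an absolute constant $C$.

\begin{lemma}\label{flat}
There are a unit vector $\nu$ with $\nu_N>0$, and numbers $b(t)$ with $|b(t)|\le Cr_t$, such that
\begin{equation}\label{bmo}
\int_{B_r}(x\cdot\nu-b(t))^2\,\en(t,x)\,dx\le Cr^{N-1}\Big(1+\log\frac r{r_t}\Big)^2\qquad\text{for all }t\le0,\ r\ge r_t.
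\end{equation}
Moreover, $\psi(t,r\,\cdot)\to\1_{\{x\cdot\nu<0\}}$ in $L^1_{loc}$ as $r\to+\infty$, for each $t\le0$.
\end{lemma}

\begin{proof}
All constants below are independent of $t$ and $r$.

\emph{Step 1: a tail bound.} The function $\beta:=u(1-u)$ satisfies
$$\beta_t-\Delta\beta=(1-2u)f(u)+2|\nabla u|^2\le-c\beta+C\en.$$
Duhamel's formula from $-\infty$ and Lemma~\ref{unit} give
\begin{equation}\label{beta}
\int\beta(t,\cdot)\rho_{s,y}\le C\int_0^\infty e^{-c\tau}\Big(\int\en(t-\tau,\cdot)\rho_{s+\tau,y}\Big)d\tau\le C.
\end{equation}
Let $\Phi$ be the standard normal distribution function and $I:=\Phi'(\Phi^{-1}(\psi))$. Both $W$ and $\min(\psi,1-\psi)$ are comparable to $\beta^2$. Hence $I\le C\beta^2\sqrt{\log(1/\beta)}$, and
\begin{equation}\label{Ibound}
I+I^2/W\le C\beta.
\end{equation}

\emph{Step 2: one scale.} Fix $t\le0$ and $r\ge r_t$, and set $s=r^2$. By confinement in the direction $\eN$ and the intermediate value theorem, there is $y\in\R\eN$ such that $\int\psi(t,y+\sqrt{2s}\,z)\,d\mathbf g_N(z)=1/2$ and $|y|\le Ar$. Here $A\ge2K+1$ is a fixed constant. Write $\rho=\rho_{s,y}$.

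As in the classical relation between Gaussian isoperimetry and Bobkov's inequality \cite{Bo}, consider
$$F:=\big\{(z,z_{N+1})\in\R^{N+1}:\ \Phi(z_{N+1})<\psi(t,y+\sqrt{2s}\,z)\big\}.$$
This set has measure $1/2$. By Young's inequality, Lemma~\ref{unit}, \eqref{beta} and \eqref{Ibound},
$$\mathcal P(F)=\int\sqrt{|\nabla\psi|^2+\frac{I^2}{2s}}\ \rho\le\frac1\sigma\int\Big(\en+\frac{\sigma^2I^2}{8sW}\Big)\rho\le1+\frac Cs.$$
Integration by parts gives
$$\sqrt{2\pi}\int_F(z,z_{N+1})\,d\mathbf g_{N+1}=\Big(\int\rho\,\nabla\psi,\ -\frac1{\sqrt{2s}}\int I\rho\Big).$$
The square of the last component is at most $C/s$. So \eqref{bbj} provides a unit vector $\nu_r$ with $-\int\psi_{\nu_r}\rho\ge1-C/s$. Set $d_r(x):=(x-y)\cdot\nu_r$. Using Lemma~\ref{unit} again, and the identity $d_r\rho=-2s\,\partial_{\nu_r}\rho$, we find
\begin{equation}\label{excess}
\int\en_{\nu_r}\rho\le\frac C{r^2},\qquad\int|d_r|\,\big|\psi-\1_{\{d_r<0\}}\big|\,\rho=2s\Big(1+\int\psi_{\nu_r}\rho\Big)\le C.
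\end{equation}
Let $j:=\min(d_r^2,4A^2r^2)$. Since $j$ vanishes on $\{d_r=0\}$ and $d_r(\psi-\1_{\{d_r<0\}})\ge0$,
$$-\int j\,\psi_{\nu_r}\rho=\int(\psi-\1_{\{d_r<0\}})\,\partial_{\nu_r}(j\rho)\le2\int|d_r|\,\big|\psi-\1_{\{d_r<0\}}\big|\,\rho\le C.$$
As $\en=\en_{\nu_r}-\sigma\psi_{\nu_r}$, it follows that $\int j\,\en\,\rho\le C$. In $B_{Ar}$, one has $j=d_r^2$ and $\rho\ge cr^{1-N}$. Thus
\begin{equation}\label{ball}
\int_{B_{Ar}}\big(r^2\en_{\nu_r}+d_r^2\,\en+\en\big)\le Cr^{N-1}.
\end{equation}
On each vertical line with $|x'|<r$, the function $\psi$ passes from $3/4$ to $1/4$ inside $B_{Ar}$. Hence also
\begin{equation}\label{lower}
\int_{B_{Ar}}2W\ge\int_{B_{Ar}}\en\ge cr^{N-1}.
\end{equation}

\emph{Step 3: comparison of scales.} Let $r\le r'\le2r$. Since $W|\nu_r-\nu_{r'}|^2\le2\en_{\nu_r}+2\en_{\nu_{r'}}$, \eqref{ball} and \eqref{lower} give $|\nu_r-\nu_{r'}|\le C/r$. So $\nu_r$ has a limit $\nu$, and $|\nu_r-\nu|\le C/r$. With $b_r:=y\cdot\nu_r$, \eqref{ball} then implies
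$$\int_{B_{Ar}}(x\cdot\nu-b_r)^2\en\le Cr^{N-1}.$$
By \eqref{lower}, $|b_r-b_{r'}|\le C$. This proves \eqref{bmo} with $b(t):=b_{r_t}$, for a vector $\nu=\nu(t)$.

It also shows that $b_r=o(r)$. The second bound in \eqref{excess} then gives $\psi(t,r\,\cdot)\to\1_{\{x\cdot\nu(t)<0\}}$ in $L^1_{loc}$. Next, $|\psi_t|\le C\sqrt W$ and $\int_{B_r}\sqrt W\le Cr^{N-1/2}$, so this limit does not depend on $t$. Finally, by confinement, $\{x\cdot\nu<0\}$ does not meet the open cone $\{x_N>K|x'|\}$. Hence $\nu_N>0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thB}}\label{s64}

\emph{Step 1: $u$ is confined in the direction $\nu$ of Lemma~\ref{flat}.} We use a clearing-out argument, as in \cite{I}. Let $t\le0$ and let $y$ satisfy $|y\cdot\nu|\ge K_1(r_t+|y^\top|)$, with $K_1$ large. Set $r:=|y|$, so that $|y\cdot\nu|\ge r/2$. Set also $s:=r^{2-2/N}$ and $t':=t-s$.

We have $r_{t'}\le r/K_1+r^{1-1/N}$, so $|b(t')|\le r/8$ for large $K_1$. Then $|x\cdot\nu-b(t')|\ge r/4$ in $B_{r/8}(y)$. By \eqref{bmo}, the energy in this ball at time $t'$ is at most $Cr^{N-3}\log^2r$. Since $\en$ is bounded, \eqref{mono} gives
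$$\int\en(t,\cdot)\rho_{1,y}\le\int\en(t',\cdot)\rho_{s+1,y}\le Cr^{-1-1/N}\log^2r+Cr\,e^{-cr^{2/N}}.$$
If $u(t,y)\in[\delta,1-\delta]$, the left-hand side is bounded below by a positive constant, because $\nabla u$ is bounded. So, for large $K_1$, $u$ avoids $[\delta,1-\delta]$ in each of the two connected space-time sets $\{\pm x\cdot\nu\ge K_1(r_t+|x^\top|)\}$. The last assertion of Lemma~\ref{flat} shows that $u<\delta$ in the upper one and $u>1-\delta$ in the lower one.

\medskip
\emph{Step 2: conclusion.} Apply Lemma~\ref{riccati} with this $\nu$, with $t_0=0$, and with $b=b(-s)$. Here $t=-s$ and $\sqrt s\le r_t\le2\sqrt s$. The region in \eqref{decay} contributes at most $C$ to $H$. Outside that region, $G_s^\nu\le Cs^{-(N-1)/2}e^{-c|x|^2/s}$. Summing \eqref{bmo} over the radii $2^ir_t$, we obtain
$$H(s,b(-s))\le C\qquad\text{for all }s\ge1.$$
The nonnegative function $J(s):=s\E(s)$ therefore satisfies $sJ'\ge cJ^2$ on $[1,+\infty)$. If it were positive somewhere, it would blow up at a finite $s$. Hence $\E\equiv0$, that is,
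$$\nabla u=-\sqrt{2W(u)}\,\nu\qquad\text{for }t\le-1.$$
Since $0<u<1$, this means that $u=\varphi(x\cdot\nu+a(t))$. The equation forces $a$ to be constant. Uniqueness for the Cauchy problem extends this up to $t=0$. \qed

\subsection{Proof of Theorem~\ref{thC}}

In Steps 1 to 3, we take $u_0=\1_U$.

\medskip
\emph{Step 1: energy bound.} By \eqref{tails} and interior estimates, $\en(1,x)\le Ce^{-|x_N-\gamma(x')|}$. So $\int\en(1,\cdot)\rho_{s,y}\le C$ for all $s$ and $y$. Since $\int\rho_{s,y}=\sqrt{4\pi s}$, formula \eqref{mono} and Lemma~\ref{modica} give
$$\int\en(t,\cdot)\rho_{s,y}\le C+C\int_1^t\frac{d\tau}{\tau\sqrt{t-\tau+s}}\le C\qquad\text{for }t\ge1,\ s\ge1.$$
Thus $\int_{B_R(y)}\en(t,\cdot)\le CR^{N-1}$ for all $t\ge1$, $R\ge1$ and $y\in\R^N$.

\medskip
\emph{Step 2: growth of the level sets.} By Theorem~\ref{thA}, the functions $X_\lambda(t,\cdot)$ have a common Lipschitz constant for $t\ge1$. Let $\lambda<1/2$ and $d:=X_\lambda(t,x')-X_{1-\lambda}(t,x')$. The region between these two level sets contains a ball of radius $cd$, in which $W(u)\ge c_\lambda>0$. Step~1 gives $d\le C_\lambda$.

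Next let $1\le t<t'$ and $R\ge1+\sqrt{t'-t}$. For a cutoff $\phi$, \eqref{stress} implies
$$\frac d{dt}\int\en\,\phi^2\le-\frac12\int u_t^2\phi^2+2\int|\nabla u|^2|\nabla\phi|^2.$$
Hence $\int_t^{t'}\!\int_{B_R(y)}u_t^2\le CR^{N-1}$. By the Cauchy-Schwarz inequality and Step~1,
$$\int_{B_R(y)}|\psi(t',\cdot)-\psi(t,\cdot)|\le C\sqrt{t'-t}\,R^{N-1}.$$
Suppose that $d':=|X_{1/2}(t',x')-X_{1/2}(t,x')|$ is large. The Lipschitz and width bounds then provide a ball of radius $cd'$ in which one of $u(t,\cdot)$ and $u(t',\cdot)$ is at least $3/4$ and the other is at most $1/4$. It follows that $d'\le C(1+\sqrt{t'-t})$. Altogether, for $t,t'\ge1$,
\begin{equation}\label{Xgrowth}
|X_\lambda(t',y')-X_\mu(t,x')|\le C_{\lambda,\mu}\big(1+|x'-y'|+\sqrt{|t'-t|}\big).
\end{equation}

\medskip
\emph{Step 3: the limits.} Let $t_n\to+\infty$ and $x_n\in\R^N$. Along a subsequence, $u(t_n+\cdot,x_n+\cdot)$ converges in $C^{1,2}_{loc}$ to an entire solution $v$. Assume that $v$ is neither $0$ nor $1$. Then $0<v(0,0)<1$, so $x_n$ stays at bounded vertical distance from the graph of $X_{1/2}(t_n,\cdot)$. By \eqref{Xgrowth}, $v$ satisfies \eqref{growth}. Theorem~\ref{thB} and forward uniqueness give $v=\varphi(x\cdot\nu+a)$.

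For each $L>\ell$, Theorem~\ref{thA} shows that $v(t,x+h)\le v(t,x)$ whenever $h_N\ge L|h'|$. Hence $|\nu'|\le\ell\,\nu_N$.

\medskip
\emph{Step 4: general initial conditions.} By comparison, $u$ lies between the solution just studied and its translate by $M\eN$. Every entire limit of $u$ is therefore $0$, or $1$, or lies between two translates of a planar layer whose normal satisfies $|\nu'|\le\ell\,\nu_N$. By \cite[Theorem~3.1]{BH}, when $f$ is nonincreasing near $0$ and $1$, an entire solution lying between two translates of a planar front, here of speed zero, is itself a translate of it. This proves the inclusion for $\Omega(u)$. All the entire limits are stationary, so $\|u_t(t,\cdot)\|_\infty\to0$. \qed

\end{document}
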